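\documentclass[a4paper,11pt]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\DeclareMathOperator{\pbeta}{Beta}
\DeclareMathOperator{\pgamma}{Gamma}
\DeclareMathOperator{\pdir}{Dir}
\DeclareMathOperator{\betafun}{B}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cleq}{\mathrel{\leq_c}}

\title{Ehrhard inequalities and the convex transform order for Dirichlet and Gamma distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

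\begin{document}
\maketitle

\begin{abstract}
Ehrhard's inequality implies that every convex function of a Gaussian vector is larger than the normal distribution in the convex transform order. We prove sharp Ehrhard inequalities for Dirichlet distributions and for products of Gamma distributions. They hold for all Borel sets exactly when all parameters are at least one, and versions for monotone sets allow smaller parameters. The Brunn--Minkowski inequality is a special case and the Gaussian inequality of Ehrhard and Borell is a limit. We deduce closure theorems for the convex transform order. The distributions less skewed than \(\pgamma(b)\) are closed under convolution if and only if \(b\geq1\), and an increasing convex function of independent variables more skewed than \(\pgamma(\alpha_i)\) is more skewed than \(\pgamma(\sum\alpha_i)\). Applications include optimal skewness bounds for weighted sums and sharp bounds for the probability of exceeding the mean.
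\end{abstract}

\section{Introduction}
\label{sec:intro}

Much of the usefulness of a stochastic order depends on the operations that preserve it. The lifetime of a system or the value of a statistic is a sum, a maximum, or some other function of simpler variables, and one would like to pass from comparisons of the ingredients to a comparison of the result. For orders of size and variability many such rules are collected by Shaked and Shanthikumar~\cite{SS}. For orders of shape there are few.

The basic order of shape is the convex transform order of van Zwet~\cite{vZ}, in which \(Y\) is more skewed than \(Z\) if it is distributed as an increasing convex function of \(Z\). Van Zwet ordered the Gamma family, and Arab, Oliveira and Wiklund~\cite{AOW} determined the order on the Beta family. Results of this kind rest on explicit one-dimensional densities, and already weighted sums of independent Gamma variables are difficult. Diaconis and Perlman~\cite{DP} and Yu~\cite{Yu17} studied when the distribution functions of such sums cross only once, and Yu~\cite{Yu09} compared them with a Gamma distribution in the weaker star order.

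Two classical closure rules do exist. Barlow, Marshall and Proschan~\cite{BMP} showed that distributions with increasing failure rate, which are those less skewed than the exponential, are closed under convolution. Behind this lies the log-concavity theorem of Pr\'ekopa~\cite{Pre}. The second rule comes from Ehrhard's inequality for the standard Gaussian measure \(\gamma\) on \(\R^n\),
\begin{equation}\label{eq:ehrhard}
  \Phi^{-1}\bigl(\gamma((1-\lambda)K+\lambda L)\bigr)
  \geq(1-\lambda)\Phi^{-1}(\gamma(K))+\lambda\Phi^{-1}(\gamma(L)),
\end{equation}
where \(\Phi\) is the normal distribution function. It implies that a convex function of a Gaussian vector is more skewed than the normal distribution, a fact exploited by Paouris and Valettas~\cite{PV} and Valettas~\cite{Val}.

Inequality \eqref{eq:ehrhard} was proved by Ehrhard~\cite{Ehr} for convex sets, by Lata{\l}a~\cite{Lat} when one set is convex, and by Borell~\cite{Bor03} for all Borel sets. It has been regarded as a Gaussian phenomenon, see van Handel~\cite{vH}. Kolesnikov and Milman~\cite{KM} showed that it can fail for measures more log-concave than \(\gamma\). Ivanisvili~\cite{Iva} showed that, among even measures with smooth positive densities and enough moments, only the Gaussian ones satisfy its functional form with their own distribution function. Recently Huang, Tang and Wang~\cite{HTW} proved an analogue for multivariate Student distributions, and Byczkowski, Ma{\l}ecki and \.Zak~\cite{BMZ} did so for further rotation invariant measures. Both papers use symmetrisation and concern convex sets. One-dimensional inequalities for compactly supported \(s\)-Gaussian measures, which are symmetric Beta laws, are due to Lin and Xing; see the account in~\cite{HTW}.

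The main result of this paper is a sharp Ehrhard inequality for Dirichlet distributions, with a Beta distribution function in place of \(\Phi\). When all parameters are at least one it holds for arbitrary Borel sets. In the limit we find that the product of any number of copies of \(\pgamma(b)\), \(b\geq1\), satisfies \eqref{eq:ehrhard} with \(\Phi\) replaced by the distribution function of the reflected Gamma law. For \(b=1\) this is log-concavity, and as \(b\to\infty\) it becomes Borell's theorem. As far as we know, apart from these two extremes no product measure was known to satisfy such an inequality in every dimension. A second inequality, for monotone sets, holds for all shape parameters and has simplices as extremal sets. Together they place the two classical closure rules in a scale of rules indexed by the Gamma family.

The outline of the proof follows Borell~\cite{Bor03}: extend the measure of a set to a harmonic function, apply an inverse distribution function, and compare. In place of the heat flow we use the stick-breaking chain of Sethuraman~\cite{Set}. The key observation is that, after the transformation, the mean value property for this chain says that a certain \(L^b\) norm has a prescribed value. The theorem then follows from the triangle inequality. The ordering of Beta distributions in~\cite{AOW} supplies a monotonicity property that this computation needs.

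Section~\ref{sec:prel} fixes the terminology and Section~\ref{sec:main} states the theorems. Applications follow in Section~\ref{sec:cons}, and the theorems are proved in Section~\ref{sec:proofs}. Three elementary facts used along the way are kept for Appendix~\ref{sec:app}.

\section{Preliminaries}
\label{sec:prel}

Increasing means non-decreasing, in each coordinate if there are several. For a vector \(x\) with non-negative entries, \(|x|\) is the sum of the entries. The coordinate vectors are denoted by \(e_i\). We write \(B_{a,b}\) for a variable with the \(\pbeta(a,b)\) density \(x^{a-1}(1-x)^{b-1}/\betafun(a,b)\) on \((0,1)\), and \(G_a\) for one with the \(\pgamma(a)\) density \(x^{a-1}e^{-x}/\Gamma(a)\) on \((0,\infty)\).

\begin{definition}[Dirichlet distribution]
Let \(n\geq1\) and \(\alpha_0,\dots,\alpha_n>0\). The distribution \(\pdir(\alpha_0,\dots,\alpha_n)\) on the simplex \(\Delta=\{y\in[0,\infty)^{n+1}:|y|=1\}\) has density proportional to \(\prod_{i=0}^n y_i^{\alpha_i-1}\).
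\end{definition}

Whenever parameters \(\alpha_i\) are given we put
\[
  S=\sum_i\alpha_i,\qquad m=\min_i\alpha_i .
\]
If \(D\sim\pdir(\alpha_0,\dots,\alpha_n)\), then \(1-D_j\sim\pbeta(S-\alpha_j,\alpha_j)\).

Call a real random variable \(Z\) \emph{regular} if its distribution function \(F\) is continuous, and strictly increasing on the open interval \(J_Z=\{0<F<1\}\). The quantile function of an arbitrary \(Y\) is \(Q_Y(p)=\inf\{y:\PP(Y\leq y)\geq p\}\). Convex and concave functions of a random vector may have atoms, so we require only one of the two variables in a comparison to be regular.

\begin{definition}[Convex transform order]
Let \(Z\) be regular with distribution function \(F\). We write \(Z\cleq Y\) if \(Q_Y\circ F\) is convex on \(J_Z\), and \(Y\cleq Z\) if it is concave.
\end{definition}

Equivalently, \(Y\) is distributed as \(\varphi(Z)\) for an increasing convex, respectively concave, function \(\varphi\) on \(J_Z\). For two regular variables this is the usual order. Note that \(Y\cleq Z\) if and only if \(-Z\cleq-Y\). We shall use the results of Arab, Oliveira and Wiklund~\cite[Theorem~3]{AOW} and of van Zwet~\cite{vZ}, respectively:
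\begin{align}
  B_{a,b}\cleq B_{a',b'}&\iff a\geq a'\text{ and }b\leq b',\label{eq:beta}\\
  G_a\cleq G_{a'}&\iff a\geq a'.\label{eq:gamma}
\end{align}

The next notion expresses an inequality of Ehrhard's type.

\begin{definition}[\(Z\)-concavity]
Let \(Z\) be regular with distribution function \(F\). A random vector with law \(\mu\) is \emph{\(Z\)-concave} on a class \(\K\) of Borel sets if
\[
  \mu(K)\geq F(s)\ \text{ and }\ \mu(L)\geq F(t)
  \quad\Longrightarrow\quad
  \mu(M)\geq F((1-\lambda)s+\lambda t)
\]
for all \(K,L\in\K\), \(s,t\in J_Z\), \(\lambda\in(0,1)\) and Borel sets \(M\supseteq(1-\lambda)K+\lambda L\).
\end{definition}

In other words, for \(K,L\in\K\) of positive measure,
\begin{equation}\label{eq:conc}
  F^{-1}(\mu(M))\geq(1-\lambda)F^{-1}(\mu(K))+\lambda F^{-1}(\mu(L)).
\end{equation}
The property is unaffected by a strictly increasing affine change of \(Z\). If \(X\) is \(Z\)-concave on \(\K\), then \(Z\cleq f(X)\) for every convex \(f\) with sublevel sets in \(\K\); see Proposition~\ref{prop:convex}.

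\begin{definition}[Lower sets and the classes \(\K_j\)]
A subset \(K\) of \([0,\infty)^n\) is a \emph{lower set} if \(y\in K\) and \(0\leq x\leq y\) coordinatewise imply \(x\in K\). A subset \(K\) of \(\Delta\), or of \([0,\infty)^n\), is \emph{\((i\to j)\)-stable} if
\[
  y\in K,\quad 0\leq t\leq y_i\quad\Longrightarrow\quad y+t(e_j-e_i)\in K .
\]
Given parameters \(\alpha_i\), the class \(\K_j\) consists of the Borel sets that are \((i\to j)\)-stable for every \(i\) with \(\alpha_i<\alpha_j\).
\end{definition}

If \(\alpha_j=m\) there is no condition, and \(\K_j\) contains all Borel sets.

\section{Main results}
\label{sec:main}

Everything in the paper derives from the following inequality. All four theorems of this section are proved in Section~\ref{sec:proofs}.

\begin{theorem}\label{thm:dirichlet}
Let \(D\sim\pdir(\alpha_0,\dots,\alpha_n)\) and suppose \(\alpha_j\geq1\). Then \(D\) is \((1-D_j)\)-concave on \(\K_j\). In particular, if \(m\geq1\), the law of \(D\) satisfies \eqref{eq:conc} for all Borel sets of positive measure, with \(F\) the distribution function of \(\pbeta(S-m,m)\).
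\end{theorem}

Equality holds for the sets \(\{y\in\Delta:y_j\geq c\}\). None of the stability conditions can be omitted: if the inequality holds for the sets \(\{y_i\geq c\}\), then \(1-D_j\cleq1-D_i\), so \(\alpha_i\geq\alpha_j\) by \eqref{eq:beta}. For arbitrary sets we obtain a complete characterisation.

\begin{theorem}\label{thm:char}
Let \(D\sim\pdir(\alpha_0,\dots,\alpha_n)\) and \(a,b>0\). The following are equivalent.
\begin{enumerate}[(i)]
\item \(D\) is \(B_{a,b}\)-concave on all Borel sets.
\item \(B_{a,b}\cleq f(D)\) for every continuous convex \(f\colon\Delta\to\R\).
\item \(m\geq1\), \(a\geq S-m\) and \(b\leq m\).
\end{enumerate}
\end{theorem}

Letting one parameter tend to infinity gives two different inequalities for independent Gamma variables, according to which coordinate is distinguished.

\begin{theorem}\label{thm:gamma}
Let \(X=(X_1,\dots,X_n)\) have independent coordinates \(X_i\sim\pgamma(\alpha_i)\).
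\begin{enumerate}[(a)]
\item If \(\alpha_j\geq1\), then \(X\) is \((-X_j)\)-concave on \(\K_j\). In particular, if \(m\geq1\), then \(X\) is \((-G_m)\)-concave on all Borel sets.
\item For all \(\alpha_1,\dots,\alpha_n>0\), the vector \(X\) is \(G_S\)-concave on lower Borel sets.
\end{enumerate}
\end{theorem}

Equality holds in (a) for the sets \(\{x_j\geq c\}\) and in (b) for the simplices \(\{|x|\leq c\}\). The two parts give the two closure rules.

\begin{theorem}\label{thm:closure}
Let \(Y_1,\dots,Y_n\) be independent and let \(f\colon\R^n\to\R\) be increasing.
\begin{enumerate}[(a)]
\item If \(b\geq1\), \(Y_i\cleq G_b\) for all \(i\), and \(f\) is concave, then \(f(Y_1,\dots,Y_n)\cleq G_b\). For every \(b\in(0,1)\) this fails already for a sum of two variables.
\item If \(G_{\alpha_i}\cleq Y_i\) for all \(i\) and \(f\) is convex, then \(G_{\alpha_1+\dots+\alpha_n}\cleq f(Y_1,\dots,Y_n)\).
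\end{enumerate}
\end{theorem}

Part (a) applies to sums, minima and shortest path lengths in a network. For sums and \(b=1\) it is the theorem of Barlow, Marshall and Proschan. Part (b) applies to sums, maxima and longest path lengths. For example, decreasing failure rate, that is \(G_1\cleq Y_i\), is not preserved by convolution, but a sum of \(n\) such lifetimes is always more skewed than \(G_n\). The shape parameters in both conclusions are optimal, as one sees by taking Gamma variables with \(f(y)=y_1\) in (a) and \(f(y)=\sum y_i\) in (b).

\section{Some consequences of the main results}
\label{sec:cons}

In this section \(D\) and \(X\) are as in Theorems~\ref{thm:dirichlet} and~\ref{thm:gamma}.

\subsection{Weighted sums and order statistics}

A linear function is both convex and concave, so it can be bounded from both sides. The lower bound below needs a condition only on the parameter of the smallest weight, and the upper bound only on that of the largest.

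\begin{corollary}\label{cor:means}
Let \(Y=\sum_{i=0}^n c_iD_i\), where \(c_0\leq c_i\leq c_n\) for all \(i\). If \(\alpha_0\geq1\), then \(B_{S-\alpha_0,\alpha_0}\cleq Y\). If \(\alpha_n\geq1\), then \(Y\cleq B_{\alpha_n,S-\alpha_n}\).
\end{corollary}
\begin{proof}
The sets \(\{\sum c_iy_i\leq t\}\) belong to \(\K_0\), and the sets \(\{-\sum c_iy_i\leq t\}\) belong to \(\K_n\). Theorem~\ref{thm:dirichlet} and Proposition~\ref{prop:convex} give \(1-D_0\cleq Y\) in the first case and \(1-D_n\cleq-Y\) in the second.
\end{proof}

\begin{corollary}\label{cor:sums}
Let \(Y=\sum_{i=1}^n c_iX_i\), where \(c_1>c_2\geq\dots\geq c_n>0\).
\begin{enumerate}[(a)]
\item \(G_a\cleq Y\) if and only if \(a\geq S\).
\item If \(\alpha_1\geq1\), then \(Y\cleq G_b\) if and only if \(b\leq\alpha_1\).
\end{enumerate}
\end{corollary}
\begin{proof}
The sets \(\{\sum c_ix_i\leq t\}\) are lower sets, and the sets \(\{-\sum c_ix_i\leq t\}\) belong to \(\K_1\). So sufficiency follows from Theorem~\ref{thm:gamma}, Proposition~\ref{prop:convex} and \eqref{eq:gamma}. For necessity we may take \(c_1=1\).

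Since \(c_n|X|\leq Y\leq|X|\), we have \(\PP(Y\leq y)\asymp y^S\) as \(y\downarrow0\). The increasing map \(\varphi\) carrying \(G_a\) to \(Y\) therefore satisfies \(\varphi(x)\asymp x^{a/S}\) as \(x\downarrow0\). If it is convex, then \(\varphi(x)\leq x\varphi(1)\) for \(x\leq1\), which forces \(a\geq S\).

If \(\alpha_1\geq1\), then \(\PP(X_1>t)\leq C(1+t_+)^{\alpha_1-1}e^{-t}\) for all real \(t\). As \(Y-X_1\geq0\) and \(\E e^{Y-X_1}<\infty\), conditioning on \(Y-X_1\) gives \(\PP(Y>y)\asymp y^{\alpha_1-1}e^{-y}\) as \(y\to\infty\). Hence the increasing map \(\psi\) carrying \(Y\) to \(G_b\) satisfies
\[
  \psi(y)-y=(b-\alpha_1)\log y+O(1).
\]
A convex function cannot tend to \(+\infty\) at a logarithmic rate, so \(Y\cleq G_b\) implies \(b\leq\alpha_1\).
\end{proof}

Terms with equal weights can be merged, so the strict inequality \(c_1>c_2\) is only a normalisation. Part (a) strengthens the star order comparison of Yu~\cite{Yu09} to the convex transform order. With shapes \(1/2\) it says that every positive definite quadratic form in \(n\) independent standard normal variables is more skewed than \(\chi^2_n\).

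The next statement covers, for instance, linear combinations with non-negative coefficients of order statistics from a decreasing density.

\begin{corollary}\label{cor:order}
Let \(Y_{1:N}\leq\dots\leq Y_{N:N}\) be the order statistics of an independent sample from a distribution with convex quantile function. For \(k\leq N\) and every increasing convex \(f\colon\R^k\to\R\),
\[
  B_{k,N-k+1}\cleq f(Y_{1:N},\dots,Y_{k:N}).
\]
\end{corollary}
\begin{proof}
The quantile function \(Q\) extends continuously to \([0,1)\). Let \(D\sim\pdir(N-k+1,1,\dots,1)\), with \(k\) parameters equal to one after the first. The order statistics \((Y_{i:N})_{i\leq k}\) have the joint law of \((Q(D_1+\dots+D_i))_{i\leq k}\). The resulting function of \(D\) is convex on \(\{y\in\Delta:y_0>0\}\) and increasing in \(y_1,\dots,y_k\), so its sublevel sets belong to \(\K_0\). Apply Theorem~\ref{thm:dirichlet} and Proposition~\ref{prop:convex}.
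\end{proof}

\subsection{Probabilities of exceedance}

Following van Zwet~\cite{vZ} and~\cite{AOW}, we turn comparisons in the convex transform order into bounds on the position of the mean.

\begin{corollary}\label{cor:exceed}
Let \(f\) be continuous and convex, and assume that the expectations below are finite. If \(m\geq1\), then
\[
  \PP\bigl(f(D)\leq\E f(D)\bigr)\geq\PP\bigl(B_{m,S-m}\geq m/S\bigr),
  \qquad
  \PP\bigl(f(X)\leq\E f(X)\bigr)\geq\PP(G_m\geq m).
\]
If \(f\) is also increasing, then for arbitrary parameters
\[
  \PP\bigl(f(X)\leq\E f(X)\bigr)\geq\PP(G_S\leq S).
\]
Each bound is attained by a linear function.
\end{corollary}
\begin{proof}
If \(\varphi\) is increasing and convex, Jensen's inequality shows that \(Z\leq\E Z\) implies \(\varphi(Z)\leq\E\varphi(Z)\). By Theorems~\ref{thm:dirichlet} and~\ref{thm:gamma} and Proposition~\ref{prop:convex}, this applies with \(Z=1-D_j\), \(Z=-X_j\) and \(Z=|X|\), respectively, where \(\alpha_j=m\). These three variables attain the bounds.
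\end{proof}

For the uniform distribution on \(\Delta\) the first bound is the constant \((n/(n+1))^n\) of Gr\"unbaum~\cite{Gru}. The second is \(e^{-1}\) for \(m=1\), the value given by log-concavity. It equals \(3e^{-2}\) for \(m=2\) and tends to \(1/2\) as \(m\to\infty\), whatever the dimension.

\subsection{Geometric inequalities}

When \(m=1\), Theorem~\ref{thm:dirichlet} says that \(\mu^{1/(S-1)}\) is concave. This is the Brunn--Minkowski inequality if all parameters equal one, and otherwise a case of a theorem of Borell~\cite{Bor75}. Likewise, the statement for all Borel sets in Theorem~\ref{thm:gamma}(a) reduces to log-concavity when \(m=1\). For \(m>1\) our inequalities are stronger than these classical ones, by \eqref{eq:beta}, \eqref{eq:gamma} and Proposition~\ref{prop:weaken}.

At the other end, let all \(\alpha_i\) equal \(b\) and let \(b\to\infty\). The vector with coordinates \((b-X_i)/\sqrt b\) converges in total variation to a standard Gaussian vector. By Theorem~\ref{thm:gamma}(a) it is \(((b-X_1)/\sqrt b)\)-concave on all Borel sets. Proposition~\ref{prop:limit} then gives \eqref{eq:ehrhard} for all Borel sets, by an argument that uses neither symmetrisation nor the heat equation.

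Finally, Theorem~\ref{thm:gamma}(b) solves the isoperimetric problem for lower sets in the \(\ell_1\) distance. Let \(\Sigma=\{x\in[0,\infty)^n:|x|\leq1\}\).

\begin{corollary}\label{cor:iso}
Let \(K\) be a closed lower set and \(r,t>0\). If \(\PP(X\in K)\geq\PP(X\in r\Sigma)\), then \(\PP(X\in K+t\Sigma)\geq\PP(X\in(r+t)\Sigma)\).
\end{corollary}
\begin{proof}
The set \(K+t\Sigma\) contains \((1-\lambda)K+\lambda L\) for \(L=(t/\lambda)\Sigma\). Its probability is therefore at least \(\PP(G_S\leq(1-\lambda)r+t)\). Let \(\lambda\downarrow0\).
\end{proof}

\section{Proofs}
\label{sec:proofs}

The first four subsections prove Theorem~\ref{thm:dirichlet}. In them we relabel so that \(j=0\), and put
\[
  b=\alpha_0\geq1,\qquad a=S-b .
\]
We let \(\mu\) be the law of \(D\) and \(F_i\) the distribution function of \(1-D_i\), with inverse \(F_i^{-1}\colon[0,1]\to[0,1]\). Thus \(F=F_0\) is the distribution function of \(\pbeta(a,b)\).

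\subsection{Stick-breaking}

Let
\[
  \Omega=\{x\in[0,\infty)^{n+1}:|x|<1\},\qquad\theta(x)=1-|x| .
\]
Each \(x\in\Omega\) determines a smaller simplex \(\Delta_x=x+\theta(x)\Delta\) inside \(\Delta\). Let \(\mu_x\) be the law of \(x+\theta(x)D\). Its density on \(\Delta\) is proportional to
\begin{equation}\label{eq:density}
  \prod_{i=0}^n(y_i-x_i)^{\alpha_i-1}\mathbf 1_{\{y_i>x_i\}} .
\end{equation}
For a Borel set \(K\subseteq\Delta\) define
\[
  w_K(x)=\mu_x(K),\qquad v_K(x)=\theta(x)F^{-1}(w_K(x)).
\]
By Scheff\'e's lemma both functions are continuous on \(\Omega\). Moreover \(0\leq v_K\leq\theta\) and \(v_K(0)=F^{-1}(\mu(K))\).

Let \(W\sim\pbeta(1,S)\), and let \(I\) take the value \(i\) with probability \(\alpha_i/S\), with \(W\), \(I\) and \(D\) independent. The identity of Sethuraman~\cite{Set} states that
\begin{equation}\label{eq:stick}
  We_I+(1-W)D\quad\text{has the same law as}\quad D .
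\end{equation}
Indeed, given \(I=i\) the vector on the left is Dirichlet with \(\alpha_i\) replaced by \(\alpha_i+1\). Its density is then \(Sy_i/\alpha_i\) times that of \(D\), and averaging over \(i\) gives \eqref{eq:stick}.

For a bounded Borel function \(h\) on \(\Omega\) set \(\T h(x)=\E\,h(x+\theta(x)We_I)\). Writing \(\theta=\theta(x)\), the variable \(\theta(1-W)\) has density \(S\tau^{S-1}/\theta^S\) on \((0,\theta)\), so
\begin{equation}\label{eq:T}
  \T h(x)=\sum_{i=0}^n\frac{\alpha_i}{\theta^S}\int_0^\theta\tau^{S-1}h\bigl(x+(\theta-\tau)e_i\bigr)\,d\tau .
\end{equation}
By \eqref{eq:stick},
\begin{equation}\label{eq:harmonic}
  \T w_K=w_K .
\end{equation}

\subsection{Monotonicity}

The following lemma is where stability of the sets is needed.

\begin{lemma}\label{lem:mono}
If \(K\in\K_0\), then \(v_K(x+te_i)\leq v_K(x)\) for all \(x\in\Omega\), \(0<t<\theta(x)\) and \(i=0,\dots,n\).
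\end{lemma}
\begin{proof}
Write \(x'=x+te_i\), \(\theta=\theta(x)\) and \(\theta'=\theta-t\), and let
\[
  r=\theta F_i^{-1}(w_K(x)),\qquad r'=\theta'F_i^{-1}(w_K(x')).
\]
We first show that, for any Borel set \(K\),
\begin{equation}\label{eq:np}
  \alpha_i\geq1\quad\Longrightarrow\quad r'\leq r .
\end{equation}
This is the Neyman--Pearson argument. By \eqref{eq:density}, the density of \(\mu_{x'}\) with respect to \(\mu_x\) is \(\ell(y_i)\), where \(\ell(u)=0\) for \(u\leq x_i+t\) and \(\ell(u)\) is a positive multiple of \((1-t/(u-x_i))^{\alpha_i-1}\) otherwise. As \(\alpha_i\geq1\), the function \(\ell\) is bounded and increasing. Put \(c=x_i+\theta-r\) and \(H=\{y\in\Delta:y_i\geq c\}\). Since \(x_i'+\theta'=x_i+\theta\),
\[
  \mu_x(H)=F_i(r/\theta)=\mu_x(K),\qquad\mu_{x'}(H)=F_i(r/\theta').
\]
Consequently
\[
  \mu_{x'}(H)-\mu_{x'}(K)=\int(\mathbf 1_H-\mathbf 1_K)(y)\,\bigl(\ell(y_i)-\ell(c)\bigr)\,\mu_x(dy)\geq0,
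\]
because the integrand is non-negative. Thus \(w_K(x')\leq F_i(r/\theta')\), which proves \eqref{eq:np}. There are now two cases.
\begin{description}
\item[Case 1. \(\alpha_i\geq b\).] By \eqref{eq:beta} we have \(B_{a,b}\cleq B_{S-\alpha_i,\alpha_i}\), so \(\varphi=F^{-1}\circ F_i\) is concave on \([0,1]\). It is increasing with \(\varphi(0)=0\). Hence \(\tau\mapsto\tau\varphi(r'/\tau)\) is increasing for \(\tau\geq\theta'\), and \eqref{eq:np} gives
\[
  v_K(x')=\theta'\varphi(r'/\theta')\leq\theta\varphi(r'/\theta)\leq\theta\varphi(r/\theta)=v_K(x).
\]
This case includes \(i=0\).
\item[Case 2. \(\alpha_i<b\).] Now \(K\) is \((i\to0)\)-stable, so \(x+te_i+\theta'D\in K\) implies \(x+te_0+\theta'D\in K\). Therefore \(v_K(x+te_i)\leq v_K(x+te_0)\), which is at most \(v_K(x)\) by Case~1.\qedhere
\end{description}
\end{proof}

\subsection{The mean value property as a norm identity}

For a family \(U=(U_0,\dots,U_n)\) of bounded Borel functions on \((0,1)\) let
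\[
  \|U\|=\Bigl(\sum_{i=0}^n\alpha_i\int_0^1s^{a-1}|U_i(s)|^b\,ds\Bigr)^{1/b}.
\]
Since \(b\geq1\), this satisfies the triangle inequality.

\begin{lemma}\label{lem:integral}
Let \(v\) be a Borel function on \(\Omega\) with \(0\leq v\leq\theta\), and let \(h=F(v/\theta)\). Fix \(x\in\Omega\), and write \(\theta=\theta(x)\) and \(g_i(\tau)=v(x+(\theta-\tau)e_i)\) for \(0<\tau\leq\theta\). Suppose that \(0<r\leq\theta\), and that the Borel functions \(U_i\) satisfy \(0\leq U_i(s)\leq\theta-sr\) and
\begin{equation}\label{eq:level}
  \{\tau\in(0,\theta]:g_i(\tau)\geq sr\}\supseteq[\,sr+U_i(s),\theta\,]
\end{equation}
for all \(i\) and all \(s\in(0,1)\). Then
\begin{equation}\label{eq:integral}
  \T h(x)\geq F(r/\theta)+\frac{r^a}{b\betafun(a,b)\theta^S}\bigl((\theta-r)^b-\|U\|^b\bigr).
\end{equation}
Equality holds if all the inclusions \eqref{eq:level} are equalities and \(g_i\leq r\) for every \(i\).
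\end{lemma}
\begin{proof}
As \(S=a+b\), a change of variable gives
\begin{equation}\label{eq:scale}
  \betafun(a,b)\,\tau^{S-1}F(g/\tau)=\int_0^g u^{a-1}(\tau-u)^{b-1}\,du,\qquad0\leq g\leq\tau .
\end{equation}
So by \eqref{eq:T},
\[
  \T h(x)=\frac1{\betafun(a,b)\theta^S}\sum_{i=0}^n\alpha_iA_i,
  \qquad
  A_i=\int_0^\theta\!\int_0^{g_i(\tau)}u^{a-1}(\tau-u)^{b-1}\,du\,d\tau .
\]
By \eqref{eq:level}, the domain of integration contains all \((u,\tau)\) with \(0<u<r\) and \(u+U_i(u/r)\leq\tau\leq\theta\). Under the conditions for equality it differs from this set by a null set. Integrating first in \(\tau\), we obtain
\[
  A_i\geq\frac1b\int_0^r u^{a-1}(\theta-u)^b\,du-\frac{r^a}{b}\int_0^1s^{a-1}U_i(s)^b\,ds,
\]
with equality under those conditions. Next,
\[
  \frac Sb\int_0^r u^{a-1}(\theta-u)^b\,du
  =\theta\int_0^r u^{a-1}(\theta-u)^{b-1}\,du+\frac{r^a(\theta-r)^b}{b},
\]
since both sides vanish at \(r=0\) and have derivative \((1+a/b)r^{a-1}(\theta-r)^b\) in \(r\). The first term on the right is \(\betafun(a,b)\theta^SF(r/\theta)\) by \eqref{eq:scale}. Summing the bounds for \(A_i\) with weights \(\alpha_i\) gives \eqref{eq:integral}.
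\end{proof}

\begin{lemma}\label{lem:norm}
Let \(K\in\K_0\) and let \(x\in\Omega\) satisfy \(v_K(x)>0\). There are Borel functions \(U_i\) with \(0\leq U_i(s)\leq\theta(x)-sv_K(x)\) such that
\begin{equation}\label{eq:profile}
  v_K\bigl(x+(\theta(x)-\tau)e_i\bigr)\geq sv_K(x)
  \quad\text{whenever}\quad sv_K(x)+U_i(s)\leq\tau\leq\theta(x),
\end{equation}
and
\begin{equation}\label{eq:norm}
  \|U\|=\theta(x)-v_K(x).
\end{equation}
\end{lemma}
\begin{proof}
Use the notation of Lemma~\ref{lem:integral} with \(v=v_K\), \(h=w_K\) and \(r=v_K(x)\). The function \(g_i\) is continuous, and increasing by Lemma~\ref{lem:mono}. It satisfies \(g_i(\tau)\leq\tau\) and \(g_i(\theta)=r\). Hence, for \(s\in(0,1)\), the set \(\{g_i\geq sr\}\) is a closed interval whose right end is \(\theta\) and whose left end is at least \(sr\). Call the left end \(sr+U_i(s)\). It increases with \(s\), so \(U_i\) is Borel. Then \eqref{eq:profile} holds, and so do the conditions for equality in \eqref{eq:integral}. Since \(\T h(x)=h(x)=F(r/\theta)\) by \eqref{eq:harmonic}, we get \eqref{eq:norm}.
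\end{proof}

\subsection{The inequality for Dirichlet distributions}

\begin{proof}[Proof of Theorem~\ref{thm:dirichlet}]
Fix \(\lambda\in(0,1)\). Assume first that \(K,L\in\K_0\) are compact and of positive measure, and let \(M_0=(1-\lambda)K+\lambda L\), which is also compact.

Call \((x,y)\in\Omega\times\Omega\) \emph{admissible} for \(z\in\Omega\) if
\[
  (1-\lambda)x+\lambda y=z,\qquad v_K(x)>0,\qquad v_L(y)>0 .
\]
Define
\[
  v^*(z)=\sup\bigl\{(1-\lambda)v_K(x)+\lambda v_L(y):(x,y)\text{ is admissible for }z\bigr\},
\]
with \(v^*(z)=0\) if there is no admissible pair. As \(\theta\) is affine, \(0\leq v^*\leq\theta\). For \(c\geq0\) the set \(\{v^*>c\}\) is a continuous image of a relatively open subset of \(\Omega\times\Omega\), hence \(\sigma\)-compact. So \(v^*\) is Borel. Put \(w^*=F(v^*/\theta)\). The only admissible pair for \(z=0\) is \((0,0)\), so our aim is to prove
\begin{equation}\label{eq:aim}
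  \mu(M_0)\geq w^*(0)=F\bigl((1-\lambda)F^{-1}(\mu(K))+\lambda F^{-1}(\mu(L))\bigr).
\end{equation}

\emph{Step 1: \(w^*\leq\T w^*\).}
At points with no admissible pair there is nothing to prove. Let \((x,y)\) be admissible for \(z\). Let \(U^K\) and \(U^L\) be given by Lemma~\ref{lem:norm} for \(K\) at \(x\) and for \(L\) at \(y\), and set
\[
  r=(1-\lambda)v_K(x)+\lambda v_L(y),\qquad U=(1-\lambda)U^K+\lambda U^L .
\]
Then \(0\leq U_i(s)\leq\theta(z)-sr\). Every \(\tau\in[sr+U_i(s),\theta(z)]\) can be written as \((1-\lambda)\tau'+\lambda\tau''\) with
\[
  \tau'\in[\,sv_K(x)+U_i^K(s),\theta(x)\,],\qquad
  \tau''\in[\,sv_L(y)+U_i^L(s),\theta(y)\,].
\]
By \eqref{eq:profile}, the points \(x'=x+(\theta(x)-\tau')e_i\) and \(y'=y+(\theta(y)-\tau'')e_i\) of \(\Omega\) satisfy \(v_K(x')\geq sv_K(x)>0\) and \(v_L(y')\geq sv_L(y)>0\). Thus \((x',y')\) is admissible for \(z+(\theta(z)-\tau)e_i\), and
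\[
  v^*\bigl(z+(\theta(z)-\tau)e_i\bigr)\geq sr .
\]
This is condition \eqref{eq:level} for \(v^*\) at \(z\). By the triangle inequality and \eqref{eq:norm},
\[
  \|U\|\leq(1-\lambda)\bigl(\theta(x)-v_K(x)\bigr)+\lambda\bigl(\theta(y)-v_L(y)\bigr)=\theta(z)-r .
\]
Lemma~\ref{lem:integral} now gives \(\T w^*(z)\geq F(r/\theta(z))\). Taking the supremum over admissible pairs completes the step.

\emph{Step 2: iteration.}
Let \((W_k,I_k)\), \(k\geq1\), be independent copies of \((W,I)\), independent of \(D\), and define
\[
  \xi_0=0,\qquad\xi_k=\xi_{k-1}+\theta(\xi_{k-1})W_ke_{I_k}.
\]
This Markov chain has transition operator \(\T\), so \(w^*(0)\leq\E w^*(\xi_k)\) by Step~1. Also \(\theta(\xi_k)=\prod_{l\leq k}(1-W_l)\to0\) almost surely. By \eqref{eq:harmonic}, the point \(\xi_k+\theta(\xi_k)D\) of \(\Delta_{\xi_k}\) has law \(\mu\) for every \(k\).

If \(w^*(z)>0\), there is an admissible pair \((x,y)\) for \(z\). Then \(\Delta_x\) meets \(K\) and \(\Delta_y\) meets \(L\), so \(\Delta_z=(1-\lambda)\Delta_x+\lambda\Delta_y\) meets \(M_0\). In the \(\ell_1\) distance \(\Delta_z\) has diameter \(2\theta(z)\). Since \(w^*\leq1\), for every \(\varepsilon>0\) we get
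\begin{align*}
  w^*(0)&\leq\PP\bigl(\dist(\xi_k+\theta(\xi_k)D,M_0)\leq2\theta(\xi_k)\bigr)\\
  &\leq\PP\bigl(\dist(D,M_0)\leq\varepsilon\bigr)+\PP\bigl(2\theta(\xi_k)>\varepsilon\bigr).
\end{align*}
Let \(k\to\infty\) and then \(\varepsilon\downarrow0\). As \(M_0\) is closed, this proves \eqref{eq:aim}.

\emph{Step 3: Borel sets.}
Let \(K,L\in\K_0\) have positive measure, and let \(M\supseteq(1-\lambda)K+\lambda L\) be Borel. For a compact \(C\subseteq K\), the set
\[
  \Bigl\{y+\sum_{i:\,\alpha_i<b}t_i(e_0-e_i):y\in C,\ 0\leq t_i\leq y_i\Bigr\}
\]
is compact, belongs to \(\K_0\), and lies between \(C\) and \(K\). By inner regularity, \(K\) can therefore be approximated in measure from within by compact members of \(\K_0\), and so can \(L\). Applying \eqref{eq:aim} to the approximating sets and passing to the limit gives \eqref{eq:conc}.
\end{proof}

\subsection{The characterisation and the Gamma case}

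From here on \(a\) and \(b\) have the meaning given in the statement being proved.

\begin{proof}[Proof of Theorem~\ref{thm:char}]
If (iii) holds, then \(B_{a,b}\cleq B_{S-m,m}\) by \eqref{eq:beta}, and (i) follows from Theorem~\ref{thm:dirichlet} and Proposition~\ref{prop:weaken}. Proposition~\ref{prop:convex} shows that (i) implies (ii).

Assume (ii), and choose \(j\) with \(\alpha_j=m\). Taking \(f(y)=1-y_j\) and using \eqref{eq:beta} gives \(a\geq S-m\) and \(b\leq m\). Next take \(f(y)=|y_j-1/3|\). Then \(Y=f(D)\) is regular with \(J_Y=(0,2/3)\). Let \(H\) and \(F\) be the distribution functions of \(Y\) and \(B_{a,b}\). By (ii) the function \(F^{-1}\circ H\) is concave on \(J_Y\), hence locally Lipschitz. Since \(F\) is smooth on \((0,1)\), it follows that \(H\) is Lipschitz near \(1/3\). On the other hand,
\[
  H(1/3)-H(1/3-\varepsilon)\geq\PP(D_j<\varepsilon)\asymp\varepsilon^m\qquad(\varepsilon\downarrow0).
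\]
Therefore \(m\geq1\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gamma}]
For \(N>\max(1,\alpha_1,\dots,\alpha_n)\) let \(D\sim\pdir(N,\alpha_1,\dots,\alpha_n)\) and \(X^{(N)}=N(D_1,\dots,D_n)\). With \(S=\alpha_1+\dots+\alpha_n\), the density of \(X^{(N)}\) on \((0,\infty)^n\) is
\[
  \frac{\Gamma(N+S)}{\Gamma(N)N^S}\Bigl(1-\frac{|x|}{N}\Bigr)_+^{N-1}\prod_{i=1}^n\frac{x_i^{\alpha_i-1}}{\Gamma(\alpha_i)} .
\]
It converges pointwise to the density of \(X\), so \(X^{(N)}\to X\) in total variation. For \(K\subseteq[0,\infty)^n\) put \(\widehat K=\{y\in\Delta:N(y_1,\dots,y_n)\in K\}\). If \(M\supseteq(1-\lambda)K+\lambda L\), then \(\widehat M\supseteq(1-\lambda)\widehat K+\lambda\widehat L\).

For (a), note that \(K\in\K_j\) implies \(\widehat K\in\K_j\), because \(N>\alpha_j\). By Theorem~\ref{thm:dirichlet}, \(X^{(N)}\) is \((-X_j^{(N)})\)-concave on \(\K_j\). For (b), if \(K\) is a lower set then \(\widehat K\) is \((i\to0)\)-stable for all \(i\geq1\). Since \(N(1-D_0)=|X^{(N)}|\), the same theorem shows that \(X^{(N)}\) is \(|X^{(N)}|\)-concave on lower Borel sets. In both cases Proposition~\ref{prop:limit} finishes the proof.
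\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closure}]
In (a) we may assume that \(Y_i=\psi_i(X_i)\), where the \(X_i\) are independent \(\pgamma(b)\) variables and the \(\psi_i\) are increasing and concave on \((0,\infty)\). The function \(-f(\psi_1(x_1),\dots,\psi_n(x_n))\) is convex on \((0,\infty)^n\). Theorem~\ref{thm:gamma}(a) and Proposition~\ref{prop:convex} give \(-G_b\cleq-f(Y_1,\dots,Y_n)\), as required.

Now let \(b<1\), and let \(F\) be the distribution function of \(G_b\). It is concave on \((0,\infty)\), so a uniform variable \(Y_2\) on \((0,1)\) satisfies \(Y_2\cleq G_b\). Take \(Y_1\sim\pgamma(b)\) independent of \(Y_2\). The sum \(Y_1+Y_2\) has the continuous density \(h(y)=F(y)-F(y-1)\). The increasing map \(\psi\) carrying the sum to \(G_b\) satisfies \(\psi'=h/(F'\circ\psi)\). Near \(y=1\) the denominator is positive and continuously differentiable, while \(h'(y)\to-\infty\) as \(y\downarrow1\). Hence \(\psi''(y)\to-\infty\), and \(\psi\) is not convex.

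In (b) we may assume that \(Y_i=\varphi_i(X_i)\), with independent \(X_i\sim\pgamma(\alpha_i)\) and increasing convex \(\varphi_i\). Each \(\varphi_i\) extends continuously to \([0,\infty)\). The function \(f(\varphi_1(x_1),\dots,\varphi_n(x_n))\) is convex and increasing on \([0,\infty)^n\), so its sublevel sets are lower sets. Apply Theorem~\ref{thm:gamma}(b) and Proposition~\ref{prop:convex}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AOW} I.~Arab, P.~E. Oliveira and T.~Wiklund. Convex transform order of Beta distributions with some consequences. \emph{Statistica Neerlandica} 75 (2021), 238--256. arXiv:2005.08204.

\bibitem{BMP} R.~E. Barlow, A.~W. Marshall and F.~Proschan. Properties of probability distributions with monotone hazard rate. \emph{Ann. Math. Statist.} 34 (1963), 375--389.

\bibitem{Bor75} C.~Borell. Convex set functions in \(d\)-space. \emph{Period. Math. Hungar.} 6 (1975), 111--136.

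\bibitem{Bor03} C.~Borell. The Ehrhard inequality. \emph{C. R. Math. Acad. Sci. Paris} 337 (2003), 663--666.

\bibitem{BMZ} T.~Byczkowski, J.~Ma{\l}ecki and T.~\.Zak. Ehrhard-type inequalities for radial measures. arXiv:2611.27935 (2026).

\bibitem{DP} P.~Diaconis and M.~D. Perlman. Bounds for tail probabilities of weighted sums of independent gamma random variables. In \emph{Topics in Statistical Dependence}, IMS, 1990, 147--166.

\bibitem{Ehr} A.~Ehrhard. Sym\'etrisation dans l'espace de Gauss. \emph{Math. Scand.} 53 (1983), 281--301.

\bibitem{Gru} B.~Gr\"unbaum. Partitions of mass-distributions and of convex bodies by hyperplanes. \emph{Pacific J. Math.} 10 (1960), 1257--1261.

\bibitem{vH} R.~van Handel. The Borell--Ehrhard game. \emph{Probab. Theory Related Fields} 170 (2018), 555--585.

\bibitem{HTW} Y.~Huang, S.~Tang and S.~Wang. From Cauchy to Gaussian: sharp lower deviations and Ehrhard-type inequality. arXiv:2610.14880 (2026).

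\bibitem{Iva} P.~Ivanisvili. A boundary value problem and the Ehrhard inequality. \emph{Studia Math.} 246 (2019), 257--293.

\bibitem{KM} A.~V. Kolesnikov and E.~Milman. Sharp Poincar\'e-type inequality for the Gaussian measure on the boundary of convex sets. arXiv:1601.02925 (2016).

\bibitem{Lat} R.~Lata{\l}a. A note on the Ehrhard inequality. \emph{Studia Math.} 118 (1996), 169--174.

\bibitem{PV} G.~Paouris and P.~Valettas. A Gaussian small deviation inequality for convex functions. \emph{Ann. Probab.} 46 (2018), 1441--1454.

\bibitem{Pre} A.~Pr\'ekopa. On logarithmic concave measures and functions. \emph{Acta Sci. Math. (Szeged)} 34 (1973), 335--343.

\bibitem{Set} J.~Sethuraman. A constructive definition of Dirichlet priors. \emph{Statist. Sinica} 4 (1994), 639--650.

\bibitem{SS} M.~Shaked and J.~G. Shanthikumar. \emph{Stochastic Orders}. Springer, 2007.

\bibitem{Val} P.~Valettas. On the tightness of Gaussian concentration for convex functions. \emph{J. Anal. Math.} 139 (2019), 341--367.

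\bibitem{Yu09} Y.~Yu. Stochastic ordering of exponential family distributions and their mixtures. \emph{J. Appl. Probab.} 46 (2009), 244--254.

\bibitem{Yu17} Y.~Yu. On the unique crossing conjecture of Diaconis and Perlman on convolutions of gamma random variables. \emph{Ann. Appl. Probab.} 27 (2017), 3893--3910.

\bibitem{vZ} W.~R. van Zwet. \emph{Convex Transformations of Random Variables}. Mathematisch Centrum, Amsterdam, 1964.

\end{thebibliography}

\appendix

\section{Elementary rules for \texorpdfstring{\(Z\)}{Z}-concavity}
\label{sec:app}

Here \(Z\) is regular with distribution function \(F\), and \(X\) is any random vector, with law \(\mu\). The first rule is familiar in the Gaussian case~\cite{PV,Val}.

\begin{proposition}\label{prop:convex}
Let \(X\) be \(Z\)-concave on \(\K\), and let \(C\) be a convex Borel set with \(\mu(C)=1\). If \(f\colon C\to\R\) is convex and \(\{x\in C:f(x)\leq t\}\in\K\) for every \(t\), then \(Z\cleq f(X)\).
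\end{proposition}
\begin{proof}
Let \(\varphi=Q_{f(X)}\circ F\) and \(s,t\in J_Z\). The sets \(K=\{f\leq\varphi(s)\}\) and \(L=\{f\leq\varphi(t)\}\) have measures at least \(F(s)\) and \(F(t)\). By convexity, \(M=\{f\leq(1-\lambda)\varphi(s)+\lambda\varphi(t)\}\) contains \((1-\lambda)K+\lambda L\). Hence \(\mu(M)\geq F((1-\lambda)s+\lambda t)\), which means that \(\varphi((1-\lambda)s+\lambda t)\leq(1-\lambda)\varphi(s)+\lambda\varphi(t)\).
\end{proof}

\begin{proposition}\label{prop:weaken}
If \(X\) is \(Z\)-concave on \(\K\) and \(Z'\) is regular with \(Z'\cleq Z\), then \(X\) is \(Z'\)-concave on \(\K\).
\end{proposition}
\begin{proof}
On \(J_{Z'}\) the distribution function of \(Z'\) is \(F\circ\varphi\), with \(\varphi\colon J_{Z'}\to J_Z\) convex. If \(\mu(K)\geq F(\varphi(s))\) and \(\mu(L)\geq F(\varphi(t))\), then
\[
  \mu(M)\geq F\bigl((1-\lambda)\varphi(s)+\lambda\varphi(t)\bigr)\geq F\bigl(\varphi((1-\lambda)s+\lambda t)\bigr).\qedhere
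\]
\end{proof}

\begin{proposition}\label{prop:limit}
Let \(X^{(N)}\) be \(Z_N\)-concave on \(\K\). If \(X^{(N)}\to X\) in total variation and \(Z_N\to Z\) in distribution, then \(X\) is \(Z\)-concave on \(\K\).
\end{proposition}
\begin{proof}
Let \(\mu_N\) be the law of \(X^{(N)}\) and \(F_N\) the distribution function of \(Z_N\). Since \(F\) is continuous, \(F_N\to F\) pointwise. Suppose that \(\mu(K)\geq F(s)\) and \(\mu(L)\geq F(t)\), and take \(s'<s\) and \(t'<t\) in \(J_Z\). For large \(N\) we have \(s',t'\in J_{Z_N}\), \(\mu_N(K)\geq F_N(s')\) and \(\mu_N(L)\geq F_N(t')\). Hence \(\mu_N(M)\geq F_N((1-\lambda)s'+\lambda t')\). Let \(N\to\infty\), and then \(s'\uparrow s\) and \(t'\uparrow t\).
\end{proof}

\end{document}
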